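\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, times, tikz}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tw}{tw}
\newcommand{\slk}{s\ell}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mxi}{(M,\xi)}
\newcommand{\Sthree}{(S^{3},\xi_{std})}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Liouville surfaces and the Bennequin bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

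\begin{abstract}
We determine which links in the standard contact $3$-sphere bound Liouville surfaces. A link attains equality in the Bennequin inequality if and only if it is strongly quasipositive, which proves the Bennequin sharpness conjecture. Moreover, every Seifert surface of maximal Euler characteristic for such a link is quasipositive. It follows that a quasipositive knot is strongly quasipositive exactly when its Seifert genus and slice genus agree.

These results come from a theorem about arbitrary tight contact $3$-manifolds: if a surface attains the Bennequin bound, then the Heegaard Floer contact invariant is a sum of invariants of contact structures in which that surface is isotopic to a Liouville surface. We also show that the conjecture is false for transverse isotopy classes, by constructing a transverse link in the $3$-sphere which attains the bound and yet bounds no Liouville surface.
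\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}\label{Sec:Preliminaries}

Throughout, $\Mxi$ is a closed, connected, oriented $3$-manifold with a positive, cooriented contact structure. Links are oriented, and a link is \emph{transverse} if a contact form is positive along it. A \emph{Seifert surface} for a link $L$ is a compact, oriented, embedded surface with boundary $L$ and without closed components. It need not be connected. For $L\subset S^{3}$ we write $\chi(L)$ for the largest Euler characteristic of a Seifert surface.

Let $\Sigma$ be a Seifert surface for a transverse link $T$. Pushing $T$ off itself along a nowhere zero section of $\xi|_{\Sigma}$ and intersecting the result with $\Sigma$ gives the \emph{self-linking number} $\slk(T,\Sigma)$. In $S^{3}$ it does not depend on $\Sigma$. The \emph{Bennequin inequality}
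\begin{equation}\label{Eq:Bennequin}
\slk(T,\Sigma)\leq-\chi(\Sigma)
\end{equation}
was proved by Bennequin \cite{Bennequin} for $\Sthree$ and by Eliashberg \cite{Eliashberg} for all tight contact manifolds. We say that $(T,\Sigma)$ \emph{attains the Bennequin bound} if equality holds.

\begin{defn}\label{Def:Liouville}
A compact oriented surface $\Sigma\subset\Mxi$ is a \emph{Liouville surface} if there is a contact form $\alpha$ such that $d\alpha$ is a positive area form on $\Sigma$ and $\alpha$ is positive along $\partial\Sigma$.
\end{defn}

This is the $3$-dimensional case of Avdek's notion of a Liouville hypersurface \cite{Avdek}. Liouville surfaces attain the Bennequin bound, and up to isotopy they are the ribbons of Legendrian graphs \cite[\S 7.2]{Avdek}.

\begin{ex}[Quasipositive surfaces]\label{Ex:SQP}
In the braid group on $n$ strands, put
\begin{equation*}
\sigma_{i,j}=(\sigma_{i}\cdots\sigma_{j-2})\,\sigma_{j-1}\,(\sigma_{i}\cdots\sigma_{j-2})^{-1},\qquad 1\leq i<j\leq n.
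\end{equation*}
Following Rudolph \cite{Rudolph:Surfaces}, a link is \emph{strongly quasipositive} if it is the closure of a product of the $\sigma_{i,j}$. A product with $k$ factors determines a Seifert surface made of $n$ disks and $k$ bands, and surfaces isotopic to these are called \emph{quasipositive}. The closed braid is a transverse link with $\slk=k-n$, so it attains the Bennequin bound. By a theorem of Baader and Ishikawa \cite{BI}, the quasipositive surfaces are the surfaces isotopic to ribbons of Legendrian graphs in $\Sthree$. Hence a surface in $S^{3}$ is quasipositive if and only if it is isotopic to a Liouville surface.
\end{ex}

\subsection{Links which bound Liouville surfaces}\label{Sec:Links}

Avdek asks in \cite[\S 7.2]{Avdek} for a description of the links in $\Sthree$ which bound Liouville surfaces. Example \ref{Ex:SQP}, together with Hayden's extension of it to all open books \cite{Hayden}, translates this into the problem of recognizing strongly quasipositive links. The expected answer is that the Bennequin bound is the only obstruction. This is the \emph{Bennequin sharpness conjecture}; see \cite{EV, HIK, IK}. It is known for fibered links by work of Hedden \cite{Hedden} and Etnyre--Van Horn-Morris \cite{EV}, for closed braids with large fractional Dehn twist coefficient by Ito--Kawamuro \cite{IK}, and for links whose genus is realized by Seifert's algorithm by Feller--Lewark--Lobb \cite{FLL}. We prove it for all links.

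\begin{thm}\label{Thm:Sphere}
Let $L\subset S^{3}$ be a link and let $\Sigma$ be any Seifert surface for $L$ with $\chi(\Sigma)=\chi(L)$. The following are equivalent.
\be
\item $L$ has a transverse representative in $\Sthree$ with $\slk=-\chi(L)$.
\item $\Sigma$ is isotopic to a Liouville surface in $\Sthree$.
\item $\Sigma$ is quasipositive.
\item $L$ is strongly quasipositive.
\ee
\end{thm}

The new implication is $(1)\Rightarrow(2)$. Since $\Sigma$ is arbitrary, the theorem also says that \emph{every} Seifert surface of maximal Euler characteristic for a strongly quasipositive link is quasipositive.

\subsection{Outline of the main construction}\label{Sec:Construction}

Suppose that $\Sigma$ attains the Bennequin bound, and make it convex. An Euler characteristic count shows that, away from the boundary, its negative region is a union of annuli. This observation goes back to \cite{EV}, where the annuli are removed by an isotopy when the link is fibered. In general no such isotopy exists if the transverse boundary is to be kept, as we will see in Section \ref{Sec:Counterexamples}.

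We therefore leave the surface in place and change the contact structure. Near a negative annulus, $\xi$ can be made invariant under rotation along the annulus. There are two ways of replacing it on this solid torus by another invariant contact structure, after which the annulus has become positive. Honda, Kazez and Mati\'{c} \cite{HKM:TQFT} proved a linear relation between the sutured invariants of the three solid tori involved. It implies that the Ozsv\'{a}th--Szab\'{o} invariant $c(\xi)\in\HF(-M)$, with coefficients in $\F=\mathbb{Z}/2\mathbb{Z}$, is the sum of the invariants of the two new contact structures. Iterating gives the main theorem of the paper, which is proved in Section \ref{Sec:Annuli}.

\begin{thm}\label{Thm:Main}
Let $\Mxi$ be tight and suppose that $(T,\Sigma)$ attains the Bennequin bound. Then there are contact structures $\xi_{1},\dots,\xi_{k}$ on $M$ such that
\be
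\item each $\xi_{j}$ agrees with $\xi$ outside a regular neighborhood of $\Sigma$ and is homotopic to $\xi$ as a plane field,
\item for each $j$, the surface $\Sigma$ is isotopic to a Liouville surface in $(M,\xi_{j})$, and
\item $c(\xi)=c(\xi_{1})+\cdots+c(\xi_{k})$.
\ee
\end{thm}

If $c(\xi)\neq 0$, then one of the $\xi_{j}$ is tight. On $S^{3}$ there is only one tight contact structure, and Theorem \ref{Thm:Sphere} follows. The relation of \cite{HKM:TQFT} has previously been used to compute contact invariants and to prove vanishing results, notably by Massot \cite{Massot} and Mathews \cite{Mathews}. What is new here is its use along an annulus in a Seifert surface, as a substitute for an isotopy.

\subsection{Applications}\label{Sec:IntroApplications}

The corollaries below are proved in Section \ref{Sec:Applications}.

\subsubsection{Quasipositivity and the slice genus}

A link is \emph{quasipositive} if it is the closure of a product of arbitrary conjugates of the generators $\sigma_{i}$. Write $\chi_{s}(L)$ for the largest Euler characteristic of a smooth oriented surface in $B^{4}$ with boundary $L$ and without closed components. The first corollary settles a question discussed, for example, in \cite{HIK}.

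\begin{cor}\label{Cor:Slice}
A link $L$ is strongly quasipositive if and only if it is quasipositive and $\chi(L)=\chi_{s}(L)$.
\end{cor}

\subsubsection{Minimal braids}

Strong quasipositivity can be read off from the genus and a single braid of minimal index.

\begin{cor}\label{Cor:Braid}
Let $L$ be the closure of a braid with $n$ strands and exponent sum $w$, where $n$ is the braid index of $L$. Then $L$ is strongly quasipositive if and only if $w-n=-\chi(L)$.
\end{cor}

\subsubsection{Murasugi sums}

Rudolph's plumbing theorem \cite{Rudolph:Plumbing} is a statement about surfaces. It now becomes a statement about links.

\begin{cor}\label{Cor:Murasugi}
Let $\Sigma\subset S^{3}$ be a Murasugi sum of Seifert surfaces $\Sigma_{1}$ and $\Sigma_{2}$, each of maximal Euler characteristic for its boundary. Then $\partial\Sigma$ is strongly quasipositive if and only if both $\partial\Sigma_{1}$ and $\partial\Sigma_{2}$ are.
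\end{cor}

\subsubsection{Other contact manifolds}

\begin{cor}\label{Cor:Other}
Suppose that $c(\xi)\neq 0$ and that every tight contact structure on $M$ which is homotopic to $\xi$ is isotopic to $\xi$. Then every surface which attains the Bennequin bound in $\Mxi$ is isotopic to a Liouville surface in $\Mxi$. This applies to all tight contact structures on lens spaces and on connected sums of copies of $S^{1}\times S^{2}$.
\end{cor}

\subsubsection{Transverse isotopy classes}

The isotopy in Theorem \ref{Thm:Sphere} is a smooth isotopy and is allowed to move the boundary. The sharpness conjecture has also been considered for transverse isotopy classes \cite{IK}. In that form it is false.

\begin{thm}\label{Thm:Transverse}
There is a transverse link $T\subset\Sthree$ with $\slk(T)=-\chi(T)$ which is not the boundary of any Liouville surface.
\end{thm}

The closure of a strongly quasipositive braid bounds a ribbon as a transverse link \cite{BI, Hayden}. So $T$ is not transversely isotopic to such a closure, although by Theorem \ref{Thm:Sphere} it is smoothly isotopic to one. The change of contact structure in Theorem \ref{Thm:Main} cannot be avoided either, even when $\xi$ is Stein fillable.

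\begin{thm}\label{Thm:Torus}
The Stein fillable contact structure on $T^{3}$ contains a surface which attains the Bennequin bound and is not smoothly isotopic to a Liouville surface.
\end{thm}

\subsection{Outline}

\textbf{Section \ref{Sec:Definitions}.} We fix notation and state the results on convex surfaces and contact invariants which we quote.

\textbf{Section \ref{Sec:Invariant}.} We construct three invariant contact structures on a solid torus and recall the relation between them.

\textbf{Section \ref{Sec:Annuli}.} We remove negative annuli and prove Theorem \ref{Thm:Main}.

\textbf{Section \ref{Sec:Applications}.} We deduce Theorem \ref{Thm:Sphere} and the corollaries.

\textbf{Section \ref{Sec:Counterexamples}.} We prove Theorems \ref{Thm:Transverse} and \ref{Thm:Torus} and list some questions which remain open.

\section{Notation and definitions}\label{Sec:Definitions}

\subsection{Notation}

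For a Legendrian knot $\Lambda$ on a surface $\Sigma$, we write $\tw(\Lambda,\Sigma)$ for the twisting of $\xi$ along $\Lambda$ relative to $T\Sigma$. If $\Lambda=\partial\Sigma$ is a Legendrian link, then $\tb(\Lambda,\Sigma)$ is the sum of the twistings of its components and $\rot(\Lambda,\Sigma)$ is its total rotation number. Every transverse link $T$ is, up to a small transverse isotopy, the positive push-off of a Legendrian link $\Lambda$, called a \emph{Legendrian approximation}, and
\begin{equation}\label{Eq:PushOff}
\slk(T,\Sigma)=\tb(\Lambda,\Sigma)-\rot(\Lambda,\Sigma).
\end{equation}
Negative stabilizations of $\Lambda$ lower its twisting and do not change $T$. See \cite{Etnyre}.

\subsection{Convex surfaces}\label{Sec:Convex}

\begin{defn}
A \emph{convex pair} on an oriented surface $F$ consists of a $1$-form $\beta$ and a function $u$ satisfying
\begin{equation}\label{Eq:Convex}
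u\,d\beta+\beta\wedge du>0.
\end{equation}
Its \emph{dividing set} is $\Gamma=\{u=0\}$, and its \emph{positive} and \emph{negative regions} are $R_{\pm}=\{\pm u\geq 0\}$.
\end{defn}

Condition \eqref{Eq:Convex} says that $\beta+u\,dz$ is a positive contact form on $F\times\R$, or on $F\times S^{1}$. It is preserved when $\beta$ and $u$ are multiplied by the same positive function. Along $\Gamma$ it says that $0$ is a regular value of $u$ and that $\beta$ is positive on $\Gamma$, oriented as the boundary of $R_{+}$. Away from $\Gamma$ its left-hand side equals $u^{2}\,d(\beta/u)$.

A surface $\Sigma\subset\Mxi$, closed or with Legendrian boundary, is \emph{convex} if it has a neighborhood $\Sigma\times[-b,b]$ on which $\xi=\ker(\beta+u\,dz)$ for a convex pair on $\Sigma$. The following facts are due to Giroux \cite{Giroux:Convex, Giroux:Bundles}, Kanda \cite{Kanda:TB} and Honda; see \cite[\S 3 and \S 5.3]{Honda}. All of the isotopies can be performed in an arbitrarily small neighborhood of $\Sigma$.

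\be
\item[(C1)] If $\partial\Sigma$ is Legendrian and each of its components has negative twisting, then $\Sigma$ is isotopic relative to its boundary to a convex surface. Every component of $\partial\Sigma$ then meets $\Gamma$. If $\Gamma$ contains $a$ arcs, then
\begin{equation*}
\tb(\partial\Sigma,\Sigma)=-a,\qquad \rot(\partial\Sigma,\Sigma)=\chi(R_{+})-\chi(R_{-}).
\end{equation*}
\item[(C2)] (Giroux's criterion.) A convex surface with no spherical components has a tight invariant neighborhood if and only if no closed component of $\Gamma$ bounds a disk in it.
\item[(C3)] (Flexibility.) Suppose that $\Sigma$ is convex with pair $(\beta_{0},u)$, and that $(\beta_{1},u)$ is a convex pair with $\beta_{1}=\beta_{0}$ near $\partial\Sigma$. Then $\Sigma$ is isotopic relative to its boundary to a convex surface with pair $(\beta_{1},u)$.
\item[(C4)] (Legendrian realization and folding.) Let $\gamma$ be a simple closed curve in the interior of a convex surface $\Sigma$, transverse to $\Gamma$. Suppose that the closure of each component of $\Sigma\setminus(\gamma\cup\Gamma)$ meets $\Gamma$. After an isotopy of $\Sigma$, the curve $\gamma$ is Legendrian with $\tw(\gamma,\Sigma)=-\frac{1}{2}\#(\gamma\cap\Gamma)$. If $\gamma$ is disjoint from $\Gamma$, then $\Sigma$ is also isotopic to a convex surface whose dividing set is $\Gamma$ together with two parallel copies of $\gamma$.
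\ee

In Section \ref{Sec:Counterexamples} we will also need Giroux's semi-local Bennequin inequality, which generalizes Kanda's bound for the $3$-torus \cite{Kanda:Torus}.

\begin{thm}[{\cite[Proposition 4.10]{Giroux:Bundles}}]\label{Thm:SemiLocal}
Let $F$ be a closed surface with a convex pair which defines a tight contact structure on $F\times\R$. Let $\gamma\subset F\times\{0\}$ be a simple closed curve, framed by $F$, whose geometric intersection number with $\Gamma$ is $i$. If an isotopy in $F\times\R$ takes $\gamma$ to a Legendrian curve, then the twisting of this curve relative to the transported framing is at most $-i/2$.
\end{thm}

\subsection{Contact invariants}\label{Sec:Floer}

All Floer homology groups have coefficients in $\F$. The invariant $c(\xi)\in\HF(-M)$ vanishes when $\xi$ is overtwisted and is non-zero when $\xi$ is Stein fillable \cite{OS}. A contact structure $\zeta$ on a compact manifold $N$ with convex boundary and dividing set $\Gamma$ has an invariant $c(\zeta)\in SFH(-N,-\Gamma)$ \cite{HKM:Sutured}. This too vanishes when $\zeta$ is overtwisted. For the complement of a standard ball in a closed manifold, it is the invariant of the closed manifold.

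\begin{thm}[{\cite[Theorem 1.1]{HKM:TQFT}, see also \cite{JZ}}]\label{Thm:Gluing}
Let $(N,\Gamma)$ be a balanced sutured manifold contained in the interior of a balanced sutured manifold $(N',\Gamma')$, with connected complement. A contact structure $\zeta'$ on the complement, with convex boundary and dividing set $\Gamma\cup\Gamma'$, induces a linear map
\begin{equation*}
\Phi_{\zeta'}:SFH(-N,-\Gamma)\rightarrow SFH(-N',-\Gamma').
\end{equation*}
It satisfies $\Phi_{\zeta'}(c(\zeta))=c(\zeta\cup\zeta')$ for every contact structure $\zeta$ on $N$ which matches $\zeta'$ along $\partial N$.
\end{thm}

When we compare contact structures on a closed manifold $M$, they will all agree on a fixed standard ball. We remove this ball in order to regard their invariants as elements of one group $\HF(-M)$.

\section{Invariant contact structures on a solid torus}\label{Sec:Invariant}

\subsection{Extending convex pairs}

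The next lemma is a relative form of an argument in \cite{Giroux:Convex}. We will use it both on Seifert surfaces and on meridian disks.

\begin{lemma}\label{Lemma:Extension}
Let $F$ be a compact oriented surface, let $u:F\rightarrow\R$ have $0$ as a regular value, and put $\Gamma=u^{-1}(0)$. Let $B\subset F$ be a compact subsurface, possibly with corners, which contains a collar of $\partial F$ and whose frontier is transverse to $\Gamma$. Suppose that
\be
\item $(\beta_{0},u)$ is a convex pair on a neighborhood of $B$, and
\item the closure of each component of $F\setminus(B\cup\Gamma)$ contains a point of $\Gamma\setminus B$.
\ee
Then there is a convex pair $(\beta,u)$ on $F$ with $\beta=\beta_{0}$ on $B$.
\end{lemma}

\begin{proof}
Along $\Gamma$, condition \eqref{Eq:Convex} reads $\beta\wedge du>0$, which is a pointwise convex condition on $\beta$. Using a partition of unity, we extend $\beta_{0}|_{B}$ to a form $\beta$ satisfying \eqref{Eq:Convex} on a neighborhood of $B\cup\Gamma$.

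Let $P$ be a component of $F\setminus(B\cup\Gamma)$. For small $\delta>0$, the set $P_{\delta}=\overline{P}\cap\{|u|\geq\delta\}$ is a compact connected surface with corners. The form $\lambda=\beta/u$ is defined near $\partial P_{\delta}$, and $d\lambda>0$ there. By (2), part of $\partial P_{\delta}$ runs along $\{|u|=\delta\}$. The form $\lambda$ is positive on this part, and its integral is at least a positive constant times $1/\delta$. The rest of $\partial P_{\delta}$ lies in the frontier of $B$ and contributes $O(\log(1/\delta))$. We may therefore fix $\delta$ so that $\int_{\partial P_{\delta}}\lambda>0$.

Choose an area form $\omega$ on $P_{\delta}$ which equals $d\lambda$ near the boundary and has total area $\int_{\partial P_{\delta}}\lambda$. If $\lambda_{0}$ is any extension of $\lambda$ over $P_{\delta}$, then $\omega-d\lambda_{0}$ is supported in the interior and has integral zero. Hence it equals $d\mu$ for some $\mu$ supported in the interior. Set $\beta=u(\lambda_{0}+\mu)$ on $P_{\delta}$, and do the same for every $P$.
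\end{proof}

\subsection{Three contact forms}\label{Sec:Three}

Fix $0<\epsilon<\pi/2$ and $b>0$, and let $I=[-\epsilon,2\pi+\epsilon]$. Let $D=I\times[-b,b]$, with coordinates $(x,z)$ and orientation $dz\wedge dx$. Let $y$ be a coordinate on $S^{1}$. On the solid torus $N=D\times S^{1}$ consider the contact form
\begin{equation}\label{Eq:Model}
\alpha_{0}=\sin x\,dy+\cos x\,dz,\qquad \alpha_{0}\wedge d\alpha_{0}=dx\wedge dy\wedge dz.
\end{equation}
It can be read in two ways. It is invariant in $z$, and then corresponds to the convex pair $(\sin x\,dy,\cos x)$ on the annulus $I\times S^{1}$. The negative region of this pair is the middle annulus $[\pi/2,3\pi/2]\times S^{1}$. It is also invariant in $y$, and then corresponds to the convex pair $(\cos x\,dz,\sin x)$ on $D$. The dividing set $K_{0}$ of this second pair consists of the three arcs $x=0,\pi,2\pi$.

Let $K_{1}$ and $K_{2}$ be the systems of arcs in Figure \ref{Fig:Triple}, which agree with $K_{0}$ near $\partial D$. In $K_{1}$, a long arc joins $(0,b)$ to $(2\pi,-b)$ and crosses $\{z=0\}$ once, at $x=\pi$. One short arc joins $(\pi,b)$ to $(2\pi,b)$ within $\{z>0\}$, and another joins $(0,-b)$ to $(\pi,-b)$ within $\{z<0\}$. The system $K_{2}$ is the reflection of $K_{1}$ in $\{z=0\}$.

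\begin{figure}[h]
\begin{tikzpicture}[scale=.8]
\foreach \s/\n in {0/0,5/1,10/2}{
  \draw (\s,-1) rectangle (\s+4,1);
  \draw[dashed] (\s,0)--(\s+4,0);
  \node at (\s+2,-1.5) {$K_{\n}$};}
\foreach \x in {1,2,3} \draw[very thick] (\x,-1)--(\x,1);
\draw[very thick] (6,1) .. controls (6,-.1) and (8,.1) .. (8,-1);
\draw[very thick] (7,1) arc (180:360:.5);
\draw[very thick] (6,-1) arc (180:0:.5);
\draw[very thick] (13,1) .. controls (13,-.1) and (11,.1) .. (11,-1);
\draw[very thick] (11,1) arc (180:360:.5);
\draw[very thick] (12,-1) arc (180:0:.5);
\end{tikzpicture}
\caption{Three dividing sets on $D$. The product of the dashed segment with $S^{1}$ will be an annulus in a Seifert surface. The segment crosses $K_{0}$ three times, and each of $K_{1}$ and $K_{2}$ once.}
\label{Fig:Triple}
\end{figure}

Fix an increasing diffeomorphism $\vartheta:I\rightarrow[-\epsilon,\epsilon]$ with $\vartheta(\pi)=0$, such that $\vartheta(x)=x$ near the left endpoint and $\vartheta(x)=x-2\pi$ near the right endpoint. Note that $\cos\vartheta>0$.

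\begin{lemma}\label{Lemma:Three}
For $j=1,2$ there is a $y$-invariant positive contact form $\alpha_{j}$ on $N$ such that
\be
\item $\alpha_{j}=\alpha_{0}$ near $\partial N$,
\item $\alpha_{j}=\sin\vartheta(x)\,dy+\cos\vartheta(x)\,dz$ near $\{z=0\}$,
\item the zero set of $\alpha_{j}(\partial_{y})$ is $K_{j}\times S^{1}$, and
\item $\ker\alpha_{j}$ is homotopic to $\ker\alpha_{0}$ as a plane field, relative to $\partial N$.
\ee
\end{lemma}

\begin{proof}
Let $B\subset D$ be the union of a thin collar of $\partial D$ and a thin strip around $\{z=0\}$. The formulas in (1) and (2) agree on the overlap and define a convex pair near $B$. We can arrange that $K_{j}$ is vertical in the strip. The signs in the two formulas then allow us to choose a function $g_{j}$ on $D$ which equals $\sin x$ near the collar, equals $\sin\vartheta(x)$ near the strip, and has $K_{j}$ as its regular zero set. Every component of $D\setminus(B\cup K_{j})$ is adjacent to $K_{j}$. Lemma \ref{Lemma:Extension} gives a convex pair $(\eta_{j},g_{j})$, and $\alpha_{j}=\eta_{j}+g_{j}\,dy$ satisfies (1)--(3).

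For (4), regard the forms $\alpha_{0},\alpha_{1},\alpha_{2}$ as nowhere zero sections of $T^{*}D\oplus\R$ which agree near $\partial D$. The homotopy class of such a section relative to $\partial D$ is determined by the signed number of zeros of $\eta_{j}$ in $\{g_{j}>0\}$. The form $\eta_{j}$ is positive along $K_{j}$. By the Poincar\'{e}--Hopf theorem, this signed number is determined by $\chi(\{g_{j}\geq0\})$ and the germ of the section along $\partial D$. In all three cases $\{g_{j}\geq 0\}$ consists of two disks.
\end{proof}

\subsection{The three-term relation}

Round the corners of $D$ inside the collar on which the three forms agree. The characteristic foliation of $\partial N$ is $S^{1}$-invariant, and is tangent to the $S^{1}$-direction or singular exactly along the six circles $\partial K_{0}\times S^{1}$. These are alternately repelling and attracting. Thus $\partial N$ is convex, and its dividing set $\Gamma_{6}$ consists of six longitudes. Write $\zeta_{j}=\ker\alpha_{j}$.

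\begin{thm}[Honda--Kazez--Mati\'{c} {\cite[\S 7]{HKM:TQFT}}]\label{Thm:Relation}
In $SFH(-N,-\Gamma_{6})$ we have
\begin{equation*}
c(\zeta_{0})=c(\zeta_{1})+c(\zeta_{2}).
\end{equation*}
\end{thm}

This is often called the bypass relation; see also \cite{Massot, Mathews}. As everything below rests on it, we recall the argument.

\begin{proof}
The group $SFH(-N,-\Gamma_{6})$ splits along relative $\mathrm{Spin}^{c}$ structures as $\F\oplus\F^{2}\oplus\F$; see \cite[\S 9]{Juhasz}. By Lemma \ref{Lemma:Three}(4), the three classes lie in the same summand.

Each $K_{j}$ has two arcs which join adjacent points of $\partial D$. Fix $j$, and attach to $N$ an $S^{1}$-invariant collar whose dividing set closes these two arcs up into circles and extends the remaining two endpoints to the new boundary. With this collar, $\zeta_{j}$ becomes overtwisted by (C2). Each of the other two dividing sets becomes a single arc, which describes the standard neighborhood of a Legendrian knot. The invariant of that neighborhood generates its sutured Floer homology $\F$.

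Theorem \ref{Thm:Gluing} therefore provides, for each $j$, a linear functional which is $0$ on $c(\zeta_{j})$ and $1$ on the other two classes. So the three classes are non-zero and pairwise distinct. They must be the three non-zero vectors of $\F^{2}$, whose sum is zero.
\end{proof}

\begin{cor}\label{Cor:Relation}
Suppose that $(N,\zeta_{0})$ is contact embedded in $\Mxi$. Let $\xi'$ and $\xi''$ be obtained from $\xi$ by replacing $\zeta_{0}$ with $\zeta_{1}$ and $\zeta_{2}$, respectively. Then $\xi'$ and $\xi''$ are homotopic to $\xi$ as plane fields, and $c(\xi)=c(\xi')+c(\xi'')$.
\end{cor}

\begin{proof}
The first claim is Lemma \ref{Lemma:Three}(4). For the second, remove a standard ball from $M\setminus N$. Apply to Theorem \ref{Thm:Relation} the map which Theorem \ref{Thm:Gluing} associates to the rest of $M\setminus N$.
\end{proof}

\section{Removing negative annuli}\label{Sec:Annuli}

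In this section we prove Theorem \ref{Thm:Main}.

\subsection{Dividing sets of surfaces which attain the bound}

Let $\Sigma$ be a convex surface with Legendrian boundary and no closed components. A \emph{half-disk} is a disk in $\Sigma$ bounded by one arc of $\Gamma$ and one arc of $\partial\Sigma$. We call a component of $R_{+}$ \emph{outer} if it meets $\partial\Sigma$, and \emph{inner} otherwise.

\begin{defn}\label{Def:NearlyPositive}
We say that $\Sigma$ is \emph{nearly positive} if
\be
\item every component of $\partial\Sigma$ meets $\Gamma$,
\item every component of $R_{-}$ is either a half-disk or an annulus disjoint from $\partial\Sigma$, and
\item no inner component of $R_{+}$ is a disk.
\ee
The annuli in (2) are the \emph{negative annuli} of $\Sigma$.
\end{defn}

By (1), every outer component has an arc of $\Gamma$ in its boundary. The following lemma is a version for Legendrian boundary of the observation from \cite{EV} mentioned in Section \ref{Sec:Construction}.

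\begin{lemma}\label{Lemma:Count}
If $\Mxi$ is tight and $(T,\Sigma)$ attains the Bennequin bound, then $\Sigma$ is isotopic to a nearly positive surface.
\end{lemma}

\begin{proof}
Isotope $\Sigma$ so that its boundary is a Legendrian approximation of $T$ with negative twisting on each component, and make $\Sigma$ convex by (C1). Condition (1) holds, and (3) follows from (C2).

Let $a$ be the number of arcs in $\Gamma$. Then $\chi(\Sigma)=\chi(R_{+})+\chi(R_{-})-a$. Combining this with \eqref{Eq:PushOff} and (C1), we get
\begin{equation*}
0=\slk(T,\Sigma)+\chi(\Sigma)=2\big(\chi(R_{-})-a\big)=2\sum_{Q}\big(\chi(Q)-a(Q)\big).
\end{equation*}
Here $Q$ ranges over the components of $R_{-}$, and $a(Q)$ is the number of arcs of $\Gamma$ in $\partial Q$.

If $a(Q)\geq 1$, then $\chi(Q)\leq 1\leq a(Q)$, with equality throughout only for a half-disk. If $a(Q)=0$, then $Q$ is disjoint from $\partial\Sigma$, has non-empty boundary, and is not a disk by (C2). In this case $\chi(Q)\leq0$, with equality only for an annulus. So no term of the sum is positive. Hence every term vanishes, which gives (2).
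\end{proof}

\begin{lemma}\label{Lemma:NoAnnuli}
A nearly positive surface without negative annuli is isotopic to a Liouville surface.
\end{lemma}

\begin{proof}
For small $\delta>0$, the surface $\Sigma^{\circ}=\{u\geq\delta\}$ is obtained from $\Sigma$ by removing slightly enlarged half-disks. After rounding corners it is isotopic to $\Sigma$. Near $\Sigma^{\circ}$ the contact structure is defined by $dz+\lambda$, where $\lambda=\beta/u$ and $d\lambda>0$.

Each component of $\partial\Sigma^{\circ}$ consists alternately of arcs of $\partial\Sigma$, on which $\lambda$ vanishes, and arcs of $\{u=\delta\}$, on which $\lambda$ is positive. Choose a $C^{1}$-small function $f$ on $\Sigma^{\circ}$ which has positive derivative along the arcs of the first kind. Then $\lambda+df$ is positive along all of the boundary arcs, and it remains positive when the corners are rounded. This is the form which $dz+\lambda$ induces on the graph $\{z=f\}$. Hence that graph is a Liouville surface.
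\end{proof}

\subsection{Removing one annulus}

\begin{defn}
A negative annulus $Q$ is \emph{removable} if every component of $R_{+}$ adjacent to $Q$ has in its boundary a component of $\Gamma\setminus\partial Q$.
\end{defn}

\begin{prop}\label{Prop:Removal}
Let $\Sigma\subset\Mxi$ be nearly positive and let $Q$ be a removable negative annulus. After an isotopy of $\Sigma$, there are contact structures $\xi'$ and $\xi''$ on $M$ such that
\be
\item both agree with $\xi$ outside a small neighborhood of $Q$ and are homotopic to $\xi$,
\item in both, $\Sigma$ is convex with negative region $R_{-}\setminus Q$, and
\item $c(\xi)=c(\xi')+c(\xi'')$.
\ee
In both new contact structures $\Sigma$ is nearly positive.
\end{prop}

\begin{proof}
Let $(\beta,u)$ be the convex pair of $\Sigma$. Choose an annular neighborhood $A=I\times S^{1}$ of $Q$ in the interior of $\Sigma$ which meets $\Gamma$ only in $\partial Q$. Choose positively oriented coordinates $(x,y)$ on it with $Q=[\pi/2,3\pi/2]\times S^{1}$. The functions $u$ and $\cos x$ vanish transversely on the same curves and have the same sign. After multiplying the pair by a positive function, we may assume that $u=\cos x$ near $A$.

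Let $B$ be the union of $A$ and a thin collar of $\partial\Sigma$. Define $\beta_{0}$ to be $\sin x\,dy$ near $A$ and $\beta$ near the collar. Because $Q$ is removable, every component of $\Sigma\setminus(B\cup\Gamma)$ is adjacent to $\Gamma\setminus B$. Lemma \ref{Lemma:Extension} therefore extends $\beta_{0}$ to a convex pair $(\beta_{1},u)$ on $\Sigma$. By (C3), after an isotopy of $\Sigma$ we have $\xi=\ker(\beta_{1}+u\,dz)$ on a neighborhood $\Sigma\times[-b,b]$.

On $A\times[-b,b]$ this contact form is the model form $\alpha_{0}$ of \eqref{Eq:Model}. Let $\xi'$ and $\xi''$ be obtained by replacing it with $\alpha_{1}$ and $\alpha_{2}$. Statements (1) and (3) are Corollary \ref{Cor:Relation}.

By Lemma \ref{Lemma:Three}(1) and (2), both new contact forms are $z$-invariant on a thinner neighborhood of $\Sigma$. They are given there by the pair $(\beta_{1},u)$ outside $A$, and by $(\sin\vartheta\,dy,\cos\vartheta)$ on $A$. Since $\cos\vartheta>0$, the whole of $A$ now lies in the positive region. This proves (2).

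Finally, the new positive component containing $Q$ contains the old components adjacent to $Q$. Being the union of these with an annulus, it cannot be an inner disk, since each of them still has a component of $\Gamma\setminus\partial Q$ in its boundary. The other components of $R_{+}$ are unchanged. So $\Sigma$ is nearly positive.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Lemma \ref{Lemma:Count} we may assume that $\Sigma$ is nearly positive. We prove the conclusion of the theorem for every nearly positive surface, in a contact manifold which need not be tight. Let $p$ be the number of inner components and $m$ the number of negative annuli. We use induction on $(p,m)$, ordered lexicographically. If $m=0$, take $k=1$ and $\xi_{1}=\xi$, and apply Lemma \ref{Lemma:NoAnnuli}. Assume that $m>0$.

\smallskip
\noindent\textbf{Case 1: $p=0$.} All components of $R_{+}$ are outer, so each has an arc of $\Gamma$ in its boundary. Every negative annulus is then removable. Proposition \ref{Prop:Removal} replaces $\xi$ by two contact structures with complexity $(0,m-1)$.

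\smallskip
\noindent\textbf{Case 2: $p>0$.} Every component of $\Sigma$ has boundary and so contains an outer component of $R_{+}$. Hence some negative annulus $Q$ joins an outer component to an inner component $P$.

If $P$ has at least two boundary circles, then $Q$ is removable. Otherwise $P$ has positive genus, because it is not a disk. Choose a non-separating simple closed curve in $P$ and fold along it, using (C4). This creates one more negative annulus and replaces $P$ by a connected inner component with three boundary circles. The surface is still nearly positive, $p$ is unchanged, and $Q$ is now removable.

Apply Proposition \ref{Prop:Removal} to $Q$. In both new contact structures the inner component adjacent to $Q$ has merged with an outer one, so $p$ has decreased by one.

\smallskip
In either case $c(\xi)=c(\xi')+c(\xi'')$, and the induction hypothesis applies to $\xi'$ and $\xi''$. Taking the two resulting lists of contact structures together proves the statement for $\xi$. All of the isotopies and modifications take place in a regular neighborhood of the original surface.
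\end{proof}

\section{Applications of Theorem \ref{Thm:Main}}\label{Sec:Applications}

\subsection{The $3$-sphere}

\begin{proof}[Proof of Theorem \ref{Thm:Sphere}]
Assume (1). After an ambient isotopy, $\Sigma$ is bounded by a transverse link with $\slk=-\chi(\Sigma)$. Since $c(\xi_{std})\neq 0$, one of the contact structures $\xi_{j}$ of Theorem \ref{Thm:Main} has $c(\xi_{j})\neq0$, and so is tight. By Eliashberg's classification \cite{Eliashberg}, an isotopy of $S^{3}$ takes $\xi_{j}$ to $\xi_{std}$. It takes a Liouville surface for $\xi_{j}$ to a Liouville surface for $\xi_{std}$, and (2) follows.

The implication $(2)\Rightarrow(3)$ is the result of \cite{Avdek, BI} recalled in Example \ref{Ex:SQP}, and $(3)\Rightarrow(4)$ holds by definition. If (4) holds, then $L$ has a transverse representative and a quasipositive Seifert surface $\Sigma'$ with $\slk=-\chi(\Sigma')\geq-\chi(L)$. The Bennequin inequality forces equality, which is (1).
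\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Slice}]
Let $L$ be the closure of a product of $k$ conjugates of generators in the braid group on $n$ strands. The closed braid is a transverse link with $\slk=k-n$, and Rudolph \cite{Rudolph:Slice} proved that $\chi_{s}(L)=n-k$. If $\chi(L)=\chi_{s}(L)$, then condition (1) of Theorem \ref{Thm:Sphere} holds.

Conversely, if the factors are of the form $\sigma_{i,j}$, then $L$ is quasipositive and $n-k\leq\chi(L)\leq\chi_{s}(L)=n-k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Braid}]
The generalized Jones conjecture, proved by Dynnikov--Prasolov \cite{DP} and by LaFountain--Menasco \cite{LM}, implies that a braid of minimal index maximizes $w-n$ among all braids with closure $L$. Every transverse link in $\Sthree$ is transversely isotopic to a closed braid \cite{Bennequin}, so $w-n$ is the maximal self-linking number of $L$. Now apply Theorem \ref{Thm:Sphere}.
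\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Murasugi}]
By Gabai \cite{Gabai}, $\Sigma$ also has maximal Euler characteristic. So by Theorem \ref{Thm:Sphere}, each of the three surfaces is quasipositive exactly when its boundary is strongly quasipositive. By Rudolph \cite{Rudolph:Plumbing}, $\Sigma$ is quasipositive exactly when $\Sigma_{1}$ and $\Sigma_{2}$ are.
\end{proof}

\subsection{Other contact manifolds}

\begin{proof}[Proof of Corollary \ref{Cor:Other}]
Since $c(\xi)\neq0$, one of the $\xi_{j}$ in Theorem \ref{Thm:Main} is tight. It is homotopic to $\xi$, and hence isotopic to $\xi$ by hypothesis. This proves the first statement.

The tight contact structures on a lens space are Stein fillable and lie in distinct homotopy classes \cite{Honda}. A connected sum of copies of $S^{1}\times S^{2}$ has a unique tight contact structure, which is Stein fillable; see \cite{Colin, Eliashberg}.
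\end{proof}

\section{Surfaces which cannot be made Liouville}\label{Sec:Counterexamples}

The two examples in this section each contain a negative annulus which cannot be removed by an isotopy of the permitted kind. In both cases the obstruction is Theorem \ref{Thm:SemiLocal}.

\subsection{A transverse link in the $3$-sphere}

We prove Theorem \ref{Thm:Transverse}. The idea is to fold an annulus, trap a transverse knot in each of the two pockets of the fold, and then add components which make the Seifert surface unique.

\smallskip
\noindent\textbf{Step 1: A folded annulus.} The circle acts freely on $S^{3}\subset\mathbb{C}^{2}$ by
\begin{equation*}
(z_{1},z_{2})\mapsto(e^{i\theta}z_{1},e^{-i\theta}z_{2}),
\end{equation*}
preserving the standard contact form $\alpha$. Let $\pi:S^{3}\rightarrow S^{2}$ be the quotient map. The function $g=\alpha(\partial_{\theta})$ is a positive multiple of $|z_{1}|^{2}-|z_{2}|^{2}$. It descends to $S^{2}$, where it vanishes transversely along the equator $E$. The fibers over $S^{2}\setminus E$ are transverse knots, oriented by $g\,\partial_{\theta}$.

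Choose coordinates $(s,t)\in\R^{2}$ on a disk in $S^{2}$ so that $E$ is the $s$-axis and $g$ has the sign of $t$. Let $\sigma$ be the arc $\{t=\sin s,\ s\in I\}$, with $I$ as in Section \ref{Sec:Three}. It crosses $E$ three times, and its endpoints $p_{\pm}$ lie in $\{\pm g>0\}$. Together with $E$ it bounds two bigons, which contain the points
\begin{equation*}
q_{+}=(\pi/2,1/2),\qquad q_{-}=(3\pi/2,-1/2).
\end{equation*}
Orient the annulus $A_{0}=\pi^{-1}(\sigma)$ so that its boundary is a transverse link. An $S^{1}$-invariant section of $\xi$ over $A_{0}$ pushes $\partial A_{0}$ to two fibers disjoint from $A_{0}$. Hence $\slk(\partial A_{0})=0$.

Let $C$ be the boundary of a thin disk neighborhood of $\sigma$, and let $N_{0}$ be the preimage of this disk. The curve $C$ meets $E$ in six points. Exactly four of the components of $S^{2}\setminus(C\cup E)$ are bigons, and each of these contains one of the points $p_{\pm},q_{\pm}$.

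\smallskip
\noindent\textbf{Step 2: The link.} Let $N_{\pm}$ be thin tubular neighborhoods of the fibers over $q_{\pm}$. Inside $N_{\pm}$ choose a Liouville annulus $A_{\pm}$ which has that fiber as one of its boundary components. Such an annulus is obtained from the ribbon of a Legendrian approximation by a contact isotopy supported in $N_{\pm}$.

By Myers' theorem \cite{Myers}, the complement of $N_{0}\cup N_{+}\cup N_{-}$ contains a knot $\ell$ whose exterior $H$ in this complement is irreducible, has incompressible boundary, and contains no essential annuli. Take $\ell$ to be Legendrian, and let $A_{\ell}$ be its ribbon, contained in a thin tubular neighborhood $N_{\ell}$. Put
\begin{equation*}
\Sigma=A_{0}\sqcup A_{+}\sqcup A_{-}\sqcup A_{\ell},\qquad T=\partial\Sigma.
\end{equation*}
Then $T$ is a transverse link with eight components, and $\slk(T)=0=-\chi(\Sigma)$. The Bennequin inequality gives $\chi(T)=0$.

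\smallskip
\noindent\textbf{Step 3: Other Seifert surfaces.} Suppose that $T$ bounds a Liouville surface $\Sigma'$. Then $\chi(\Sigma')=-\slk(T)=0$.

The exterior $X$ of $T$ is the union of $H$ and the four pieces $N_{*}\cap X$. Each of these pieces is the product of a pair of pants with a circle. So $X$ is irreducible with incompressible boundary, and no component of $\Sigma'$ is a disk. It follows that $\Sigma'$ consists of annuli. Each of them joins two different boundary tori of $X$, and so is essential.

Let $A'$ be the component of $\Sigma'$ which contains the fiber over $p_{+}$. Isotope it in $X$ to meet $\partial H$ minimally. Since $H$ contains no essential annuli, it is then disjoint from $H$, and so lies in $N_{0}\cap X$. An essential annulus in the product of a pair of pants with a circle is isotopic to a vertical one. Moreover, there is only one isotopy class of arcs joining two given boundary circles of a pair of pants. Therefore $\partial A'=\partial A_{0}$, and $A'\cap X$ is isotopic in $X$ to $A_{0}\cap X$.

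Now return to the original position of $A'$ and extend it slightly beyond its boundary. A thin standard neighborhood of this Liouville annulus has convex boundary, with dividing set parallel to the boundary of the annulus \cite[\S 3.2]{Avdek}. We obtain a convex torus $S$ with two dividing curves. It is isotopic to $\pi^{-1}(C)$ in the complement of $T$, by an isotopy which takes the dividing curves to fibers.

\smallskip
\noindent\textbf{Step 4: The contradiction.} The fibers over $p_{\pm}$ and $q_{\pm}$ are components of $T$. So the isotopy of Step 3 takes place in $\pi^{-1}(F)$, where $F$ is obtained from $S^{2}$ by removing sufficiently small disks around these four points. Trivialize $\pi^{-1}(F)=F\times S^{1}$, and write $\alpha=\eta+g\,d\theta$, so that $(\eta,g)$ is a convex pair on $F$.

The curve $C\times\{0\}$ corresponds to a curve on $S$ which meets the dividing set in two points. By (C4), it is isotopic in $F\times S^{1}$ to a Legendrian curve with twisting $-1$ relative to the framing given by $\pi^{-1}(C)$. This framing agrees with the one given by $F\times\{0\}$, because the two surfaces are transverse along the curve. The isotopy of the curve lifts to $F\times\R$.

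Form a closed surface $\widehat{F}$ by attaching a once-punctured torus to each boundary circle of $F$. Extend $g$ so that in each of these tori it vanishes along a single circle parallel to the boundary. By Lemma \ref{Lemma:Extension}, $(\eta,g)$ extends to a convex pair on $\widehat{F}$. No dividing curve bounds a disk, so $\widehat{F}\times\R$ is tight by (C2). By the last sentence of Step 1, $C$ forms no bigons with the dividing set in $\widehat{F}$. Their geometric intersection number is therefore $6$.

Theorem \ref{Thm:SemiLocal} now bounds the twisting by $-3$, whereas we have realized the value $-1$. This contradiction proves Theorem \ref{Thm:Transverse}.\qed

\subsection{A surface in the $3$-torus}

\begin{proof}[Proof of Theorem \ref{Thm:Torus}]
The Stein fillable contact structure on $T^{3}=(\R/2\pi\mathbb{Z})^{3}$ is defined by $\alpha=\sin x\,dy+\cos x\,dz$. Let $h(x)=\int_{0}^{x}\sin^{2}t\,dt$, so that $h(x+2\pi)=h(x)+\pi$. Then
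\begin{equation*}
S=\{(x,y,h(x))\},\qquad \gamma(x)=\big(x,-\tfrac{1}{2}\sin^{2}x,h(x)\big),\qquad x\in\R/4\pi\mathbb{Z},
\end{equation*}
are an embedded torus and a Legendrian knot on it. The torus is convex with respect to $\partial_{z}$, and its dividing set is $\{\cos x=0\}$. Thus $\tw(\gamma,S)=-2$.

Let $A\subset S$ be the annulus $\{x\in I\}$, with $\epsilon$ small. Its boundary is transverse, and $\slk(\partial A,A)=0$ by invariance in $y$. Attach to $A$ a thin ribbon along the Legendrian arc $\gamma\setminus A$. This adds one positive hyperbolic point to the characteristic foliation and keeps the boundary transverse. The result is a once-punctured torus $\Sigma$ with $\slk(\partial\Sigma,\Sigma)=1=-\chi(\Sigma)$.

The curve $\gamma$ is non-separating in $\Sigma$. The contact planes make one full negative turn relative to $\Sigma$ as $\gamma$ crosses $A$, and stay close to $T\Sigma$ along the ribbon. So $\tw(\gamma,\Sigma)=-1=\tw(\gamma,S)+1$.

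Suppose that $\Sigma$ is isotopic to a Liouville surface. Apply (C4) to the convex boundary of a standard neighborhood of that surface. It shows that $\gamma$ is isotopic to a Legendrian knot with twisting $0$ relative to the framing from $\Sigma$, and hence $-1$ relative to the framing from $S$.

Pass to the cover $T^{2}\times\R$ in which $y\in\R$. The contact structure there is tight and $y$-invariant, with dividing set $\{\sin x=0\}$. The curve $\gamma$ lifts, and is isotopic within the lift of $S$ to the curve $\{y=0\}$. The framing from $S$ agrees with the framing from $T^{2}\times\{0\}$. This curve winds twice in the $x$-direction, so its geometric intersection number with the dividing set is $4$. Theorem \ref{Thm:SemiLocal} bounds the twisting by $-2$, which is a contradiction.
\end{proof}

\subsection{Questions}

The proof of Theorem \ref{Thm:Transverse} uses the fact that the folded annulus is a whole component of the Seifert surface, so it does not produce a knot.

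\begin{q}
Is there a transverse knot in $\Sthree$ which attains the Bennequin bound and bounds no Liouville surface?
\end{q}

The sharpness conjecture also has a $4$-dimensional counterpart, considered in \cite{EV, HIK}. Theorem \ref{Thm:Sphere} answers it when $\chi(L)=\chi_{s}(L)$. Our method relies on convex surface theory and says nothing about the remaining cases.

\begin{q}
If a link $L\subset S^{3}$ has a transverse representative with $\slk=-\chi_{s}(L)$, must $L$ be quasipositive?
\end{q}

\end{document}
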